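\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\title[Lyapunov exponents and bifurcations]{Lyapunov exponents and bifurcations for automorphisms of compact complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37F46, Secondary: 37F80, 32H50, 14J50}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\tbif}{T_{\mathrm{bif}}}
\DeclareMathOperator{\supp}{Supp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\begin{document}

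\begin{abstract}
We study holomorphic families of positive entropy automorphisms of compact K\"ahler surfaces. The Lyapunov exponents of the maximal entropy measure are shown to be H\"older continuous in the parameter. When the surfaces are projective, the upper exponent is plurisubharmonic, and it is pluriharmonic exactly where saddle cycles do not bifurcate. In particular, a Kummer example bifurcates in every such family that leaves the class of Kummer examples.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}
By a \emph{family} we mean a proper holomorphic submersion $\pi:\X\to\Lambda$ onto a connected complex manifold, whose fibers $X_\lambda$ are connected compact K\"ahler surfaces, together with an automorphism $F$ of $\X$ such that $\pi\circ F=\pi$. We always assume that the restrictions $f_\lambda=F|_{X_\lambda}$ have positive entropy $\log d$. The number $d$ is the spectral radius of $f_\lambda^*$ on $H^2(X_\lambda,\rr)$, so it does not depend on $\lambda$. The standard example consists of the K3 surfaces of degree $(2,2,2)$ in $(\pp^1)^3$ which contain no line parallel to an axis, with the product of their three covering involutions.

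Each $f_\lambda$ has a canonical measure of maximal entropy $\mu_\lambda$, with Lyapunov exponents $\chi^-(\lambda)<0<\chi^+(\lambda)$ \cite{c1,c2}. Our first result concerns their regularity.

\begin{thm}\label{thm:holder}
In any family, $\chi^+$ and $\chi^-$ are locally H\"older continuous functions on $\Lambda$.
\end{thm}

The same then holds for the Hausdorff dimension of $\mu_\lambda$, which is equal to $(1/\chi^+-1/\chi^-)\log d$ (see \cite{cd}).

\medskip

Our main purpose is to show that the single function $\chi^+$ detects the bifurcations of saddles of all periods. Each $f_\lambda$ has finitely many periodic curves, and we call a saddle periodic point \emph{free} if it lies on none of them. The other saddles must be disregarded. For instance, blowing up a sink creates a saddle, which changes type when the two multipliers of the sink acquire the same modulus.

\begin{defi}\label{def:stable}
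The family is \emph{stable} over an open set $U\subset\Lambda$ if the following holds for every $n\geq1$ and every holomorphic map $p:\dd\to\pi^{-1}(U)$ with $F^n\circ p=p$: if $p(t)$ is a free saddle for some $t$, then it is a saddle for all $t$. The \emph{bifurcation locus} is the complement of the union of all such open sets.
\end{defi}

\begin{thm}\label{thm:main}
Consider a family whose fibers are projective surfaces. Then $\chi^+$ is plurisubharmonic and $\chi^++\chi^-$ is pluriharmonic. The family is stable over an open set $U$ if and only if $\chi^+$ is pluriharmonic on $U$. Hence the bifurcation locus is the support of the positive closed current
$$\tbif=dd^c\chi^+.$$
\end{thm}

No assumption is made on the Jacobian, so volume preserving maps are included. The morphism $\pi$ is not required to be projective or K\"ahler.

Recall that a \emph{Kummer example} is an automorphism obtained from an affine automorphism of a torus by a finite quotient and birational modifications. Combining Theorem \ref{thm:main} with the rigidity theorem of Cantat and Dupont \cite{cd} gives the following.

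\begin{cor}\label{cor:kummer}
In the setting of Theorem \ref{thm:main}, let $f_{\lambda_0}$ be a Kummer example. Then either all nearby $f_\lambda$ are Kummer examples, or $\lambda_0$ lies in the bifurcation locus. If $\lambda_0$ is isolated among Kummer parameters and $m=\dim\Lambda\geq 1$, then $\lambda_0$ lies in the support of the measure $\tbif^m$.
\end{cor}

On a projective K3 surface the Jacobian at a periodic point has modulus 1. So in the second case, $f_{\lambda_0}$ is then a limit of automorphisms having a cycle with both multipliers on the unit circle.

Over an algebraic base, the average multiplier controls every individual one.

\begin{cor}\label{cor:alg}
In the setting of Theorem \ref{thm:main}, assume that $\Lambda$ is a quasi-projective curve. If $\chi^+$ is not constant, the bifurcation locus is non-empty. If $\chi^+$ is constant, the multipliers of every free saddle are constant along the family.
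\end{cor}

We do not prove that stability implies topological conjugacy on $\supp(\mu_\lambda)$. Nor do we decide whether a non-trivial stable family must consist of Kummer examples.

\subsection{Rational maps and H\'enon maps}
The model for these statements is the theory of rational maps of $\pp^1$. There the Lyapunov exponent is continuous by a theorem of Ma\~n\'e \cite{mane}, and DeMarco \cite{demarco} identified the support of its Laplacian with the bifurcation locus. Berteloot, Bianchi and Dupont \cite{bbd} extended this to endomorphisms of $\pp^k$. These works make essential use of the critical set, which is empty for a diffeomorphism.

For polynomial automorphisms of $\cc^2$, Bedford and Smillie \cite{bs3} showed that $\chi^+$ is plurisubharmonic (psh for short). Dujardin \cite{du1} proved that it is continuous, by counting the critical points of the escape rate function along unstable manifolds. A notion of stability for these maps was introduced by Dujardin and Lyubich \cite{dl} and studied further by Berger and Dujardin \cite{bd}. Definition \ref{def:stable} is modeled on it.

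Two basic tools of this theory are missing on a compact surface. No orbit escapes, so there are no escaping critical points to count. And holomorphically moving points are not bounded functions of the parameter, so they need not form a normal family.

Let us also mention the continuity theorem of Buzzi, Crovisier and Sarig \cite{bcs}, which concerns $C^\infty$ diffeomorphisms in real dimension 2.

\subsection{Methods}
Both theorems rest on a large deviation estimate for the derivative (Lemma \ref{lem:ldt}), which we obtain by an integration by parts on the projectivized tangent bundle. Deriving lower bounds for derivatives from volume growth is a familiar idea (see \cite{bls,dt}), and so is the passage from large deviations to H\"older continuity (see \cite{gs}).

The estimate shows that a suitable average of $\log\norm{Df_\lambda^N}$ is equal to $N\chi^+(\lambda)$ up to a \emph{bounded} error. The Laplacian of this average counts the parameters at which the $N$-th iterate of one hyperplane section is tangent to another. If $\chi^+$ is harmonic, there are therefore only $O(d^N)$ tangencies, instead of about $Nd^N$. A Riemann--Hurwitz count, in the manner of \cite{bls}, then produces many holomorphic sections of $\pi$.

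In the limit the Green currents vanish on these sections, and this property is our substitute for boundedness. Related uses of curves on which the Green currents vanish appear in the study of the Fatou set \cite{ds,c2}. Here we build barrier functions that are subharmonic along all such sections, and deduce from them that saddles persist.

\subsection{Outline}
Theorem \ref{thm:holder} is proved in Section \ref{sec:holder} and Theorem \ref{thm:main} in Section \ref{sec:bif}. The two corollaries are derived in \S\ref{subs:cor}. We normalize $dd^c$ so that $dd^c\log\abs{z}=\delta_0$ in $\cc$.

\section{Proof of Theorem \ref{thm:holder}}\label{sec:holder}

\subsection{Basics}\label{subs:basics}
The following facts about an automorphism $f$ of a compact K\"ahler surface $X$, with $d>1$, can be found in \cite{c2}.
\begin{itemize}
\item[-] There are nef classes $\theta^\pm$ with $f^*\theta^\pm=d^{\pm1}\theta^\pm$ and $\theta^+\cdot\theta^-=1$. The powers of $f^*$ are bounded on their orthogonal complement in $H^2(X,\rr)$.
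\item[-] The class $\theta^\pm$ contains a unique positive closed current $T^\pm$, and it has continuous potentials. The measure $\mu=T^+\wedge T^-$ is ergodic and gives no mass to local analytic curves.
\item[-] An irreducible curve $C$ is periodic if and only if $(\theta^++\theta^-)\cdot C=0$. There are finitely many such curves.
\end{itemize}

The theorem is local, so we work over a small ball in $\Lambda$. By the theorem of Kodaira and Spencer \cite{ks}, the fibers carry K\"ahler forms $\omega_\lambda$ depending smoothly on $\lambda$, and we fix any such choice. We drop $\lambda$ from the notation. \emph{In this section all constants, including those implicit in $\lesssim$ and $O(\cdot)$, are locally uniform in $\lambda$.} The positive constants $c$ and $C$ may change from line to line.

Set $S_n^\pm=d^{-n}(f^{\pm n})^*\omega$ and $S_\infty^\pm=([\omega]\cdot\theta^\mp)\,T^\pm$. We recall the proof of the next standard lemma, because we need its uniformity.

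\begin{lem}\label{lem:pot}
For $0\leq j\leq n\leq\infty$ with $j$ finite, we have $S_n^\pm-S_j^\pm=\beta+dd^cu$, where $\beta$ is a smooth closed form, $u$ is continuous, and $\norm{\beta}_\infty+\norm{u}_\infty\lesssim d^{-j/2}$.
\end{lem}

\begin{proof}
Let $h(\alpha)$ be the harmonic representative of a real $(1,1)$ class $\alpha$. Then $f^*h(\alpha)=h(f^*\alpha)+dd^cv(\alpha)$, where the function $v(\alpha)$ has mean zero. By elliptic theory, the linear maps $h$ and $v$ are bounded for the sup norm, locally uniformly in $\lambda$. Let $\alpha_n$ be the class of $S_n^+$, so that $\alpha_n=\alpha_\infty+O(d^{-n})$. By induction,
$$S_n^+=h(\alpha_n)+dd^cu_n,\qquad u_n=\sum_{i=0}^{n-1}d^{-i-1}\,v(\alpha_{n-1-i})\circ f^i.$$
The function $u_n$ differs from $\sum_{i\geq0}d^{-i-1}v(\alpha_\infty)\circ f^i$ by $O((n+1)d^{-n})$. So $S_n^+$ converges at the required rate to a positive closed current in the class $\alpha_\infty$, which must be $S_\infty^+$. The same argument applies to $f^{-1}$.
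\end{proof}

The mass of $S_m^-\wedge S_n^+$ is bounded above and below. Let $\nu_{m,n}$ be the probability measure proportional to it. Applying Lemma \ref{lem:pot} to each factor in turn and integrating by parts, we get, for every smooth function $\phi$,
\begin{equation}\label{eq:equi}
\abs{\int\phi\,d\nu_{m,n}-\int\phi\,d\mu}\lesssim\norm{\phi}_{C^2}\,d^{-\min(m,n)/2}.
\end{equation}

\subsection{The projectivized tangent bundle}
Let $\rho:Y\to X$ be the bundle of complex tangent lines. We write its points as $(x,e)$, where $e$ is a unit vector, and denote by $\tilde f$ the automorphism of $Y$ induced by $Df$.

Put $\Theta=dd^c\log\norm{\sigma}$, where $\sigma$ is any local non-vanishing holomorphic section of the tautological line bundle. This closed form restricts on each fiber to the Fubini--Study form of area 1, and its class is $\tilde f$-invariant. If the constant $A$ is large, then
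$$\omega_1=\tfrac12\big(A\omega-\rho_*(\Theta^2)\big)\quad\text{and}\quad\kappa=\Theta+\rho^*\omega_1$$
are K\"ahler forms on $X$ and $Y$, and $\rho_*(\kappa^2)=A\omega$. Define
$$R_m=A^{-1}d^{-m}\,\tilde f^m_*(\kappa^2).$$
This is a positive closed $(2,2)$ form with $\rho_*R_m=S_m^-$. Its mass $\int R_m\wedge\kappa$ is bounded, because the class of $(\tilde f^m)^*\kappa$ is $O(d^m)$.

Let $\tilde\nu_{m,n}$ be the probability measure proportional to $R_m\wedge\rho^*S_n^+$. Then
$$\rho_*\tilde\nu_{m,n}=\nu_{m,n}\quad\text{and}\quad\tilde f_*\tilde\nu_{m,n+1}=\tilde\nu_{m+1,n}.$$

\subsection{Large deviations}
The next lemma says that a typical direction for $\tilde\nu_{m,n}$ is contracted in the past.

\begin{lem}\label{lem:ldt}
For $0\leq k\leq m$ and $n\geq0$,
$$\tilde\nu_{m,n}\set{(x,e):\ \|Df^{-k}_xe\|\geq d^{-k/4}}\lesssim e^{-ck}.$$
\end{lem}

\begin{proof}
Put $\ell(x,e)=\log\|Df_x^{-k}e\|$ and $\psi=\log\big(1+d^{k/2}\exp(2\ell)\big)$. The function $\psi$ is positive, and is at least $\log2$ on the set in question. So it suffices to show that $\int\psi\,R_m\wedge\rho^*S_n^+\lesssim e^{-ck}$.

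We begin with $n=0$. Since $\log(1+s^2)\leq s$ for $s\geq 0$, we have
$$\psi\circ\tilde f^m(x,v)\leq d^{k/4}\,\frac{\|Df_x^{m-k}\|}{\norm{Df_x^mv}}.$$
Moreover $\kappa^2\wedge\rho^*(f^m)^*\omega\lesssim\norm{Df^m}^2\kappa^3$. For a $2\times2$ matrix $M$, the mean of $\norm{Mv}^{-1}$ over $\pp^1$ is at most $2\norm{M}^{-1}$. We pull back by $\tilde f^m$ and integrate along the fibers of $\rho$. Using the Cauchy--Schwarz inequality and the bound $\int\|Df^j\|^2\omega^2\lesssim\int\omega\wedge(f^j)^*\omega\lesssim d^j$, we obtain
\begin{equation}\label{eq:n0}
\int\psi\,R_m\wedge\rho^*\omega\lesssim d^{k/4-m}\int_X\|Df^{m-k}\|\,\norm{Df^m}\,\omega^2\lesssim d^{-k/4}.
\end{equation}

Next, $dd^c\ell=\tilde f^k_*\Theta-\Theta\geq-P$, where $P=\rho^*f^k_*\omega_1+\kappa$. As $\psi$ is a convex function of $\ell$ with derivative in $[0,2]$, we get $dd^c\psi\geq-2P$. Since $k\leq m$,
$$\int P\wedge R_m=d^{-m}\int\omega_1\wedge f_*^{m-k}\omega+\int\kappa\wedge R_m\lesssim1.$$
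The signed measure $dd^c\psi\wedge R_m$ has integral zero, so its total variation is bounded independently of $k$ and $m$.

Now fix $j\leq n$ and write $S_n^+=S_j^++\beta+dd^cu$ as in Lemma \ref{lem:pot}. We have $S_j^++\beta\lesssim C^j\omega$. Hence, by Stokes' Theorem and \eqref{eq:n0},
$$\int\psi\,R_m\wedge\rho^*S_n^+=\int\psi\,R_m\wedge\rho^*(S_j^++\beta)+\int(u\circ\rho)\,dd^c\psi\wedge R_m\lesssim C^jd^{-k/4}+d^{-j/2}.$$
The final bound also holds for $j>n$, because then $S_n^+\leq C^j\omega$. We conclude by taking $j=\lfloor\e k\rfloor$ for a small fixed $\e>0$.
\end{proof}

\subsection{Conclusion}
Let $g(x,e)=\log\norm{Df_xe}$. This is a smooth function on $Y$.

\begin{prop}\label{prop:exp}
For all $m,n\geq0$ we have $\abs{\int g\,d\tilde\nu_{m,n}-\chi^+}\lesssim e^{-c\min(m,n)}$.
\end{prop}

\begin{proof}
Denote by $\sigma_1\geq\sigma_2$ the singular values of a linear map, and by $\abs{\cdot}$ its Hilbert--Schmidt norm. Lemma \ref{lem:ldt} applied to $f^{-1}$ shows that
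$$\nu_{m,n}\set{\sigma_2(Df^k)\geq d^{-k/4}}\lesssim e^{-ck}\quad\text{for }k\leq n.$$
Let $k\leq m$ and put $M_x=Df^k_{f^{-k}(x)}$. Since $\nu_{m,n}=f^k_*\nu_{m-k,n+k}$, this estimate and Lemma \ref{lem:ldt} give
\begin{equation}\label{eq:dom}
\sigma_2(M_x)\,\|M_x^{-1}e\|\leq d^{-k/2}
\end{equation}
outside a set of $\tilde\nu_{m,n}$-measure $O(e^{-ck})$.

Let $e_1,e_2\in T_xX$ be unit vectors along the long and short axes of the image of the unit ball under $M_x$. The norm $\|M_x^{-1}e\|$ is at least $1/\sigma_1$ and at least $\abs{\langle e,e_2\rangle}/\sigma_2$. So \eqref{eq:dom} implies that both $\sigma_2/\sigma_1$ and $\abs{\langle e,e_2\rangle}$ are at most $d^{-k/2}$. Consider the function on $X$ given by
$$g_k(x)=\log\frac{\abs{Df_x\,M_x}}{\abs{M_x}}=\frac12\log\frac{\sigma_1^2\norm{Df_xe_1}^2+\sigma_2^2\norm{Df_xe_2}^2}{\sigma_1^2+\sigma_2^2}.$$
The first expression shows that $g_k$ is smooth, with $\norm{g_k}_{C^2}\lesssim C^k$. The second shows that $g_k$ is bounded independently of $k$, and that $g_k(x)=g(x,e)+O(d^{-k/2})$ when \eqref{eq:dom} holds. With \eqref{eq:equi}, we get for $k\leq m$
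\begin{equation}\label{eq:chik}
\int g\,d\tilde\nu_{m,n}=\chi_k+O\big(e^{-ck}+C^kd^{-\min(m,n)/2}\big),\quad\text{where }\chi_k=\int g_k\,d\mu.
\end{equation}

Letting $m,n\to\infty$, we see that $\abs{\chi_{k+1}-\chi_k}\lesssim e^{-ck}$. By invariance of $\mu$,
$$\sum_{k<N}\chi_k=\int\log|Df^N|\,d\mu-\log\sqrt2,$$
so the limit of $\chi_k$ is $\chi^+$. Therefore $\chi_k=\chi^++O(e^{-ck})$. It remains to take $k=\lfloor\e\min(m,n)\rfloor$ in \eqref{eq:chik}, with $\e$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
In a smooth trivialization of the family, the chain rule shows that $\int g\,d\tilde\nu_{n,n}$ is a smooth function of $\lambda$, with derivative $O(C^n)$. Hence for every $n$,
$$\abs{\chi^+(\lambda)-\chi^+(\lambda')}\lesssim e^{-cn}+C^n\abs{\lambda-\lambda'}.$$
Choosing $n$ so that the two terms are comparable proves that $\chi^+$ is H\"older continuous. For $\chi^-$, replace $f$ by $f^{-1}$.
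\end{proof}

The following consequence will be the starting point of the next section.

\begin{cor}\label{cor:bounded}
$\displaystyle\int\log\norm{Df^N}\,d\nu_{0,N}=N\chi^++O(1)$.
\end{cor}

\begin{proof}
By the chain rule and Proposition \ref{prop:exp},
$$\int\log\norm{Df_x^Nv}\,d\tilde\nu_{0,N}(x,v)=\sum_{m=0}^{N-1}\int g\,d\tilde\nu_{m,N-m}=N\chi^++O(1).$$
The form $\kappa^2\wedge\rho^*(f^N)^*\omega$ is comparable to $\|Df_x^N\|^2\kappa^3$. So the conditional measures of $\tilde\nu_{0,N}$ on the fibers of $\rho$ have uniformly bounded densities. Finally, the mean of $\log(\norm{M}/\norm{Mv})\geq 0$ over $\pp^1$ is bounded independently of the matrix $M$.
\end{proof}

\section{The bifurcation current}\label{sec:bif}

In this section the fibers are projective, and we prove Theorem \ref{thm:main}. A family can be pulled back by any holomorphic map $\dd\to\Lambda$, so \emph{until \S\ref{subs:concl} we assume that $\Lambda$ is a disk}. For $D\subset\Lambda$ we write $\X_D=\pi^{-1}(D)$.

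\subsection{Preparation}\label{subs:prep}
If $b_1(X_\lambda)>0$, then $X_\lambda$ is a blown-up torus and $f_\lambda$ comes from an affine map \cite{c2}. The exponents are then $\pm\frac12\log d$. The multipliers of a periodic point outside the exceptional curves are determined by the action on $H^1$, so they are locally constant. In Definition \ref{def:stable} the characteristic polynomial at $p(t)$ is thus independent of $t$, and the theorem holds. \emph{From now on we assume that $b_1(X_\lambda)=0$.}

Since $\Lambda$ is Stein, $H^1(\X,\mathcal O)=0$, and $H^2(\X,\mathcal O)$ is the space of sections of the vector bundle $R^2\pi_*\mathcal O$. By the exponential sequence, a class in $H^2(\X,\mathbb Z)=H^2(X_\lambda,\mathbb Z)$ either is of type $(1,1)$ only for a discrete set of parameters, or is the class of a unique line bundle $\mathcal L$ on $\X$. In the second case $h^0(X_\lambda,\mathcal L)$ is constant outside a discrete set.

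We call a parameter \emph{general} if it avoids all these discrete sets. All but countably many parameters are general. If $\lambda_0$ is general, then by Grauert's theorem every line bundle on $X_{\lambda_0}$ and each of its sections extend to a neighborhood of $X_{\lambda_0}$. In particular, over a small disk $D\ni\lambda_0$ we have an embedding $\X_D\subset D\times\pp^r$.

\begin{lem}\label{lem:free}
Let $p$ be a holomorphic section of $\pi$. The set of $\lambda$ such that $p(\lambda)$ lies on a periodic curve is either countable or equal to $\Lambda$.
\end{lem}

\begin{proof}
The condition means that $p(\lambda)$ lies on an effective divisor whose class is orthogonal to $\theta^++\theta^-$. If it holds for uncountably many $\lambda$, then a single class occurs uncountably often, and this class comes from a line bundle $\mathcal L$ on $\X$. By the semicontinuity theorem, the set of $\lambda$ for which $\mathcal L|_{X_\lambda}$ has a non-zero section vanishing at $p(\lambda)$ is analytic. So it is equal to $\Lambda$.
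\end{proof}

Assume now that $\X_D\subset D\times\pp^r$. Let $\omega$ be the pull-back of the Fubini--Study form to $\X_D$, and use its restrictions as the forms $\omega_\lambda$ of Section \ref{sec:holder}. Areas are measured with the K\"ahler form $\Omega=\omega+dd^c\abs{\lambda}^2$. Put $\hat S_n^\pm=d^{-n}(F^{\pm n})^*\omega$.

The proof of Lemma \ref{lem:pot} applies on $\X_D$, over compact subsets of $D$. Indeed, on the real span of the Chern classes of line bundles on $\X_D$, we can define $h$ linearly by means of curvature forms, with $h([\omega])=\omega$. The functions $v(\alpha)$ exist because a line bundle is determined by its class. Therefore $\hat S_n^\pm$ converges, with locally uniformly convergent potentials, to a current $\hat S_\infty^\pm$. This limit is a positive multiple of a positive closed current $\hat T^\pm$ of class $\theta^\pm$, which has continuous potentials and satisfies $F^*\hat T^\pm=d^{\pm1}\hat T^\pm$. We put $\hat T=\hat T^++\hat T^-$.

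By the Chern--Levine--Nirenberg inequality, for every $D'\Subset D$,
\begin{equation}\label{eq:cln}
\sup_{0\leq m,n\leq\infty}\ \int_{\X_{D'}}\Omega\wedge\hat S_m^-\wedge\hat S_n^+<\infty.
\end{equation}

\subsection{Counting tangencies}
Let $s$ and $s'$ be independent standard Gaussian linear forms on $\cc^{r+1}$, viewed as sections of $L=\mathcal O(1)$. We denote the expectation by $\ee$. Consider
$$Z_N=\set{s=0}\cap\set{s'\circ F^N=0}\subset\X_D.$$
By Sard's theorem, almost surely this intersection is transverse and $Z_N$ is a smooth curve. Almost surely, it also has no component contained in a fiber. Indeed, the components of the curves $f_\lambda^N(X_\lambda\cap\set{s=0})$ depend on one parameter, while containing a given curve imposes at least two conditions on a hyperplane.

Thus $\pi:Z_N\to D$ is a branched covering, of degree
$$\delta_N=\int_{X_\lambda}\omega\wedge(f_\lambda^N)^*\omega\asymp d^N.$$
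By Crofton's formula, $\ee[Z_N]=\omega\wedge(F^N)^*\omega$, and the same formula holds in each fiber.

Let $\tau_N$ be the push-forward to $D$ of the ramification divisor of this covering. This measure counts the parameters at which the image under $f_\lambda^N$ of the first hyperplane section is not transverse to the second.

\begin{prop}\label{prop:count}
We have
$$\frac{\ee\,\tau_N}{\delta_N}=N\,dd^c\chi^++dd^cb_N+m_N,$$
where the functions $b_N$ and the total variations of the signed measures $m_N$ are locally bounded in $D$, uniformly in $N$. In particular $\ee\,\tau_N/(N\delta_N)\to dd^c\chi^+$.
\end{prop}

\begin{proof}
Let $J$ be the wedge product of the differentials of $s$ and $s'\circ F^N$ in the direction of the fibers. Along $Z_N$ it is a holomorphic section of $K_{\X/\Lambda}\otimes L\otimes(F^N)^*L$, and its zero divisor is the ramification divisor. Let $\Xi_N$ be the curvature form of this bundle for the metrics induced by the Fubini--Study metric. The Poincar\'e--Lelong formula gives
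\begin{equation}\label{eq:pl}
\tau_N=dd^c\Big(\sum_{x\in Z_N\cap X_\lambda}\log\norm{J(x)}\Big)+\pi_*(\Xi_N\wedge[Z_N]).
\end{equation}

We have $\pm\Xi_N\lesssim\Omega+(F^N)^*\omega$. Over $D'\Subset D$, the mass of $\Omega\wedge\omega\wedge(F^N)^*\omega$ is $O(d^N)$ by \eqref{eq:cln}. So is the mass of $\omega\wedge(F^N)^*\omega^2$, since it equals that of $F^N_*\omega\wedge\omega^2$. Hence the expectation of the last term in \eqref{eq:pl} is $\delta_Nm_N$, with $m_N$ as stated.

For the first term, fix $\lambda$. Conditionally on $x\in Z_N$, the value $J(x)$ has the law of $\xi\wedge(\xi'\circ Df_x^N)$, where $\xi$ and $\xi'$ are independent isotropic Gaussian covectors. If $\sigma_1\geq\sigma_2$ are the singular values of $Df_x^N$, then up to a normalizing constant $\norm{J(x)}$ has the law of $\sigma_1Q$, where
$$Q=\abs{\xi_1\xi_1'+(\sigma_2/\sigma_1)\,\xi_2\xi_2'}$$
and the $\xi_i,\xi_i'$ are independent standard complex Gaussian variables. In the Kac--Rice formula \cite{aw}, this law is weighted by the real Jacobian $\norm{J}^2$. Thus
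$$\ee\sum_{x\in Z_N\cap X_\lambda}\log\norm{J(x)}=\int_{X_\lambda}\Big(\log\sigma_1+\frac{\ee(Q^2\log Q)}{\ee(Q^2)}+\mathrm{const}\Big)\,\omega\wedge(f_\lambda^N)^*\omega.$$
Here $\ee(Q^2)\geq1$ and $\ee(Q^2\abs{\log Q})$ is bounded. By Corollary \ref{cor:bounded}, the right hand side equals $\delta_N(N\chi^+(\lambda)+O(1))$. The same computation bounds $\ee\sum\abs{\log\norm{J}}$ locally uniformly in $\lambda$, so Fubini's theorem allows us to take expectations in \eqref{eq:pl}.
\end{proof}

\begin{cor}\label{cor:sh}
On $\Lambda$, the function $\chi^+$ is subharmonic and $\chi^++\chi^-$ is harmonic.
\end{cor}

\begin{proof}
The measures $\tau_N$ are positive, and their law is unchanged if $F$ is replaced by $F^{-1}$. So $dd^c\chi^+=dd^c(-\chi^-)\geq0$ near every general parameter. The conclusion therefore holds outside a closed countable set. Such a set is polar, hence removable, since $\chi^\pm$ are continuous.
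\end{proof}

\subsection{Null sections}

\begin{defi}
A holomorphic section $\gamma$ of $\pi$ over a disk $D'\subset D$ is \emph{null} if $\gamma^*\hat T=0$, that is, if the local potentials of $\hat T$ are harmonic along $\gamma$.
\end{defi}

If $\gamma$ is null, then so is $F^n\circ\gamma$ for every $n\in\mathbb Z$.

\begin{lem}\label{lem:compact}
Let $\gamma_j$ be sections over $D'$ with locally uniformly bounded area, such that $\int_{D'}\gamma_j^*\hat T\to0$. Assume that for some $\lambda_1\in D'$, $\gamma_j(\lambda_1)$ converges to a point $x$ which lies on no periodic curve. Then there is a null section over $D'$ through $x$.
\end{lem}

\begin{proof}
By Bishop's theorem (see \cite{chirka}), a subsequence of the curves $\gamma_j(D')$ converges to an effective holomorphic 1-chain $Z$ whose support contains $x$. Since $\pi$ is proper, $\pi_*Z=[D']$. So $Z$ consists of one section $\gamma$ and of compact curves contained in fibers.

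As $\hat T$ has continuous potentials, $\hat T\wedge Z=0$. Hence $\gamma$ is null, and each compact component $C$ satisfies $(\theta^++\theta^-)\cdot C=0$. These components are thus periodic curves, so $x=\gamma(\lambda_1)$.
\end{proof}

\begin{prop}\label{prop:null}
Assume that $\chi^+$ is harmonic on $\Lambda$. Then for all but countably many $\lambda_0$, every sufficiently small disk $D'$ centered at $\lambda_0$ has the following property: for each $\lambda_1\in D'$, $\mu_{\lambda_1}$-almost every point lies on a null section over $D'$.
\end{prop}

\begin{proof}
Countably many disks $D$ as in \S\ref{subs:prep} cover the general parameters, so we may work in one of them. By Proposition \ref{prop:count}, the positive measures $\ee\,\tau_{2n}/\delta_{2n}$ have locally bounded mass. We restrict $n$ to a subsequence along which they converge, and exclude the countably many atoms of the limit. If $\lambda_0$ is not an atom and $D'\Subset D$ is a small disk centered at $\lambda_0$, then
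$$\ee\,\tau_{2n}(D')\leq\delta_{2n}/8\quad\text{for large }n.$$

Let $W_n=F^n(Z_{2n})\cap\X_{D'}$. By the Riemann--Hurwitz formula, a component of $W_n$ of degree $k\geq2$ over $D'$ carries at least $k-1\geq k/2$ ramification points. So at least $\delta_{2n}-2\tau_{2n}(D')$ components of $W_n$ are sections.

We have $\ee[W_n]=d^{2n}\hat S_n^-\wedge\hat S_n^+$. By \eqref{eq:cln}, the expected area of $W_n$ is $O(\delta_{2n})$. Pushing forward by $F^n$, we also get
$$\int_{\X_{D'}}\hat T^+\wedge\hat S_n^-\wedge\hat S_n^+=d^{-n}\int_{\X_{D'}}\hat T^+\wedge\hat S_{2n}^-\wedge\omega\lesssim d^{-n}.$$
The same bound holds for $\hat T^-$, so $\ee\int_{W_n}\hat T\lesssim d^{-n}\delta_{2n}$.

Fix $\lambda_1\in D'$ and a large constant $M$. Let $K_n$ be the closure of the set of points $\gamma(\lambda_1)$, where $\gamma$ ranges over all sections over $D'$ of area at most $M$ such that $\int_{D'}\gamma^*\hat T\leq d^{-n/2}$. Then
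$$\#(W_n\cap K_n)\geq\delta_{2n}-2\tau_{2n}(D')-\frac1M\,\mathrm{area}(W_n)-d^{n/2}\int_{W_n}\hat T.$$
Taking expectations gives $\nu_{n,n}(K_n)\geq1/2$ for large $n$, provided $M$ is large enough.

The compact sets $K_n$ decrease and $\nu_{n,n}\to\mu_{\lambda_1}$, so $\mu_{\lambda_1}(\bigcap K_n)\geq1/2$. By Lemma \ref{lem:compact}, almost every point of $\bigcap K_n$ lies on a null section. This property is invariant under $f_{\lambda_1}$, and we conclude by ergodicity.
\end{proof}

\subsection{Barriers}
Let $p$ be a holomorphic section of $\pi$, and let $\lambda_0$ be a general parameter such that $p(\lambda_0)$ lies on no periodic curve.

\begin{lem}\label{lem:barrier}
Over a small disk $D\ni\lambda_0$ there are holomorphic coordinates $(\lambda,z)$, with $\norm{z}<2$, on a neighborhood of $p(D)=\set{z=0}$, with the following properties. Let $B$ be the tube $\set{\norm{z}\leq1}$.
\begin{enumerate}
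\item[i.] There are functions $w_a:\X_D\to[-\infty,0]$, for $\norm{a}\leq1/2$, and a constant $C_0$ independent of $a$, such that
$$\log\norm{z-a}-C_0\leq w_a\leq\log\norm{z-a}+C_0\quad\text{on }B,$$
and $w_a\circ\gamma$ is subharmonic or identically $-\infty$ for every null section $\gamma$.
\item[ii.] If $\lambda_1\in D'\subset D$, the null sections over $D'$ with $\gamma(\lambda_1)\in B$ have locally uniformly bounded area.
\end{enumerate}
\end{lem}

\begin{proof}
The class $\theta=\theta^++\theta^-$ is a big and nef real divisor class on $X_{\lambda_0}$. By Nakamaye's theorem for real classes \cite{elmnp}, its augmented base locus is the union of the curves $C$ with $\theta\cdot C=0$, that is, of the periodic curves. This means that there is an effective $\rr$-divisor $E$ avoiding $p(\lambda_0)$ such that $\theta-[E]$ is ample.

Since $\lambda_0$ is general, $E$ extends to an effective $\rr$-divisor $\mathcal E$ on $\X_D$ when $D$ is small. The class $\theta-[\mathcal E]$ is represented by a smooth closed $(1,1)$ form. Adding the $dd^c$ of a smooth function makes this form positive on $X_{\lambda_0}$. Adding a large multiple of $dd^c\abs{\lambda}^2$ and shrinking $D$, we obtain a K\"ahler form $\Omega_1$ on $\X_D$. Then
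$$\hat T+dd^c\varphi=\Omega_1+[\mathcal E],$$
where $\varphi$ is bounded above, is continuous outside $\mathcal E$, and has logarithmic poles along $\mathcal E$. We choose the coordinates so that $\varphi$ is bounded on $\set{\norm{z}<2}$.

If $\gamma$ is null and $\gamma(\lambda_1)\in B$, then $\varphi\circ\gamma$ is subharmonic and $dd^c(\varphi\circ\gamma)\geq\gamma^*\Omega_1$. These functions are uniformly bounded above on $D'$, and uniformly bounded below at $\lambda_1$. So their Riesz masses are locally uniformly bounded, which proves \emph{ii}.

Let $\zeta(z)$ be a cut-off function, equal to 1 near $\set{\norm{z}\leq1}$ and with compact support in $\set{\norm{z}<2}$. The function $u_a=\zeta\log\norm{z-a}$, extended by zero, satisfies $dd^cu_a\geq-C\Omega_1$ with $C$ independent of $a$. Hence $dd^c(u_a+C\varphi)\geq-C\hat T$. For a large constant $C'$, the function $w_a=u_a+C\varphi-C'$ satisfies \emph{i}.
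\end{proof}

\subsection{Persistence of saddles}
We will use the fact that every free saddle of an automorphism of a projective surface belongs to the support of $\mu$ (see \cite{c2}).

\begin{prop}\label{prop:persist}
Assume that $\chi^+$ is harmonic on $\Lambda$. Let $p$ be a periodic holomorphic section which is a free saddle at some parameter. Then $p(\lambda)$ is a saddle for every $\lambda\in\Lambda$.
\end{prop}

\begin{proof}
Replacing $F$ by an iterate, we may assume that $p$ is fixed. Let $U\neq\emptyset$ be the open set of parameters where it is a saddle.

Consider a general parameter $\lambda_0\in\partial U$ which satisfies the conclusion of Proposition \ref{prop:null}, and for which $p(\lambda_0)$ lies on no periodic curve. By Lemma \ref{lem:free}, these conditions exclude only countably many points of $\partial U$. Fix a disk $D'$ centered at $\lambda_0$ to which Proposition \ref{prop:null} and Lemma \ref{lem:barrier} both apply. Fix also $\lambda_1\in D'\cap U$ such that $p(\lambda_1)$ is free, and a disk $D(\lambda_1,r_0)\subset D'$. In the first three steps we show that $D'\setminus U$ is discrete.

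\medskip

\noindent{\bf Step 1.} Null sections are equicontinuous near $p(\lambda_1)$.

Let $\gamma$ be a null section over $D'$ with $\gamma(\lambda_1)=(\lambda_1,a)$ and $\norm{a}\leq1/2$. The function $w_a\circ\gamma$ is subharmonic, non-positive, and at most $\log\abs{\lambda-\lambda_1}+O(1)$ near $\lambda_1$. By the maximum principle,
$$w_a\circ\gamma\leq\log(\abs{\lambda-\lambda_1}/r_0)\quad\text{on }D(\lambda_1,r_0).$$
On $\set{\norm{z}=1}$ we have $w_a\geq-C_0-\log2$. So for $\abs{\lambda-\lambda_1}<r_0e^{-C_0}/2$, the section cannot leave $B$, and
\begin{equation}\label{eq:lip}
\norm{z(\gamma(\lambda))-a}\leq e^{C_0}\abs{\lambda-\lambda_1}/r_0.
\end{equation}

\medskip

\noindent{\bf Step 2.} We find a null section inside the unstable manifold of $p$.

By the unstable manifold theorem, there is $\e\in(0,1/2)$ such that for $\lambda$ close to $\lambda_1$, every backward orbit staying in $\set{\norm{z}\leq2\e}$ converges to $p(\lambda)$ at a uniform exponential rate.

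The point $p(\lambda_1)$ lies in $\supp(\mu_{\lambda_1})$, and its local stable manifold has measure zero. So it is a limit of points of the support lying outside this manifold. Their forward orbits accumulate on a point of the local unstable manifold other than $p(\lambda_1)$. Taking a backward iterate of this point, we obtain $y\in\supp(\mu_{\lambda_1})\setminus\set{p(\lambda_1)}$ which lies on no periodic curve, and whose backward orbit stays in $\set{\norm{z}\leq\e}$.

By Proposition \ref{prop:null}, $y$ is a limit of points lying on null sections over $D'$. By Lemma \ref{lem:barrier}.\emph{ii} and Lemma \ref{lem:compact}, there is a null section $\gamma$ over $D'$ through $y$. The sections $\gamma_n=F^{-n}\circ\gamma$, $n\geq 0$, are null. By \eqref{eq:lip}, they all lie in $\set{\norm{z}\leq2\e}$ over a fixed small disk $D_1\ni\lambda_1$. Hence $\norm{z(\gamma_n)}\lesssim e^{-cn}$ on $D_1$.

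\medskip

\noindent{\bf Step 3.} This exponential convergence propagates to $D'$.

Let $D''$ be a disk with $D_1\Subset D''\Subset D'$. We have $w_0\circ\gamma_n\leq0$ on $D'$ and $w_0\circ\gamma_n\leq-cn+O(1)$ on $D_1$. By the two constants theorem, $w_0\circ\gamma_n\leq-c'n$ on $D''$ for some $c'>0$ and all large $n$. The connected set $\gamma_n(D'')$ then avoids $\set{\norm{z}=1}$. So it is contained in $B$, and
$$\norm{z(\gamma_n)}\lesssim e^{-c'n}\quad\text{on }D''.$$

Suppose that at some $\lambda\in D''$ both multipliers of $p(\lambda)$ have modulus at most 1. For a suitable norm, $f_\lambda$ is then $e^{c'/2}$-Lipschitz near $p(\lambda)$. So $\gamma(\lambda)=f_\lambda^n(\gamma_n(\lambda))$ is at distance $O(e^{-c'n/2})$ from $p(\lambda)$, and letting $n\to\infty$ gives $\gamma(\lambda)=p(\lambda)$. Since $\gamma(\lambda_1)\neq p(\lambda_1)$, such parameters form a discrete subset of $D'$.

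The same argument for $F^{-1}$ applies to the parameters where both multipliers have modulus at least 1. Therefore $D'\setminus U$ is discrete.

\medskip

\noindent{\bf Step 4: conclusion.} All but countably many points of $\partial U$ are isolated in $\partial U$, so $\partial U$ is countable. A countable set does not disconnect the disk, hence $U=\Lambda\setminus\partial U$.

The logarithm of the spectral radius of $Df_\lambda$ at $p(\lambda)$ is continuous on $\Lambda$, and is positive and harmonic on $U$. Since $\partial U$ is polar, it is harmonic on $\Lambda$. By the minimum principle it is positive everywhere. The same holds for $Df_\lambda^{-1}$, so $U=\Lambda$.
\end{proof}

\subsection{Conclusion}\label{subs:concl}
We need two known results on the periodic points of an automorphism $f$ of a projective surface.
\begin{itemize}
\item[-] The map $f^n$ has at most $d^n+o(d^n)$ isolated fixed points \cite{dnt}.
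\item[-] There are sets $P_n$ of saddle fixed points of $f^n$, with $\#P_n\sim d^n$, which equidistribute towards $\mu$ and satisfy $\frac1{nd^n}\sum_{p\in P_n}\log\abs{u_n(p)}\to\chi^+$. Here $u_n(p)$ is the expanding eigenvalue of $Df^n_p$. See \cite{du2}, which extends \cite{bls2,c1}.
\end{itemize}
By equidistribution, all but $o(d^n)$ points of $P_n$ are free.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda$ now be arbitrary. The first assertion follows from Theorem \ref{thm:holder} and from Corollary \ref{cor:sh}, applied to all holomorphic disks in $\Lambda$.

Assume that $\chi^+$ is pluriharmonic on $U$, and let $p$ be as in Definition \ref{def:stable}. After pulling back the family by $\pi\circ p$, the map $p$ becomes a periodic section and $\chi^+$ becomes harmonic. Proposition \ref{prop:persist} then shows that the family is stable over $U$.

Conversely, assume that it is stable over $U$, and restrict it to a holomorphic disk $D\Subset U$. Take a free saddle fixed by $F^n$, and let $\mathcal P$ be the irreducible component through this point of the fixed point set of $F^n$ in $\X_D$. By the implicit function theorem, $\mathcal P$ is a curve not contained in a fiber. It is proper over $D$, and its normalization is uniformized by $\dd$. By stability, all points of $\mathcal P$ are saddles. So $\mathcal P\to D$ is an unramified covering, and $\mathcal P$ is a section.

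Let $\mathcal S_n$ be the set of all sections over $D$ which consist of saddles fixed by $F^n$. They are pairwise disjoint. At each $\lambda$, their values are isolated fixed points of $f_\lambda^n$ and include all the free saddles among these. So the set of these values differs from $P_n$ by $o(d^n)$ points. The functions
$$\lambda\longmapsto\frac1{nd^n}\sum_{p\in\mathcal S_n}\log\abs{u_n(p(\lambda))}$$
are harmonic on $D$. Since $0<\log\abs{u_n}\lesssim n$, they are uniformly bounded and converge pointwise to $\chi^+$. Hence $\chi^+$ is harmonic on $D$, and it is pluriharmonic on $U$.
\end{proof}

\subsection{Kummer examples and algebraic families}\label{subs:cor}

\begin{proof}[Proof of Corollary \ref{cor:kummer}]
We argue as Bassanelli and Berteloot \cite{bb} do for Latt\`es maps. By Ruelle's inequality, $\pm\chi^\pm\geq\frac12\log d$. By \cite{cd}, both inequalities are equalities if and only if $f_\lambda$ is a Kummer example. So $\psi=\chi^+-\chi^--\log d$ is a non-negative continuous psh function, which vanishes exactly at the Kummer parameters, and $dd^c\psi=2\tbif$.

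If $\lambda_0$ is not in the bifurcation locus, then $\psi$ is pluriharmonic near $\lambda_0$ and has a minimum there. So it vanishes near $\lambda_0$.

If $\lambda_0$ is an isolated zero of $\psi$, then on the boundary of any small ball centered at $\lambda_0$ we have $\psi\geq\e$ for some $\e>0$. If $\tbif^m$ vanished in this ball, the comparison principle \cite{bt} would give $\psi(\lambda_0)\geq\e$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
A positive harmonic function on a quasi-projective curve is constant. Together with Theorem \ref{thm:main}, this gives the first assertion.

Assume that $\chi^+$ is constant, so that the family is stable. Any two points of a connected Riemann surface lie in the image of a holomorphic disk. So, as in \S\ref{subs:concl}, each free saddle lies on a curve of saddles $\mathcal P$, which is a finite unramified covering of $\Lambda$. On $\mathcal P$, the stable multiplier and the inverse of the unstable one are bounded holomorphic functions. Since $\mathcal P$ is quasi-projective, they are constant.
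\end{proof}

\end{document}
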